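\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\AND}{\quad \text{and} \quad}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ham}{ham}

\title{A nearly single exponential bound on the tensor rank\\ of the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, in characteristic zero, the $n \times n$ determinant has tensor
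rank at most $2^{O(n (\log\log n)^2)}$.
The best published upper bounds have the form $n^{(1-o(1))n}$, and the rank is
known to be at least $2^{\Omega(n)}$.
The proof replaces the Laplace expansion by a much shorter one, which is built
from compactly supported differential forms, lattice points on a sphere and a
random labeling.
We also obtain bounds of the same form for the Waring ranks of the determinant
and the Pfaffian and for the tensor rank of the mixed discriminant.
\end{abstract}

\section{Introduction}\label{sec:intro}

Our aim is to find out how many terms are needed to write the determinant of
$n$ vectors as a sum of products
\begin{equation}\label{eq:rank}
\det(v_1, \dots, v_n) = \sum_{s=1}^{r} f_{s,1}(v_1) f_{s,2}(v_2) \cdots f_{s,n}(v_n),
\end{equation}
where the $f_{s,i}$ are linear forms.
The least possible $r$ is the {\em tensor rank} of the determinant.
For the permanent, the formulas of Ryser \cite{ryser} and Glynn \cite{glynn}
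reduce the $n!$ terms of the definition to fewer than $2^n$.
For the determinant, the published savings are far smaller.
Derksen \cite{derksen} used $(5/6)^{\lfloor n/3 \rfloor} n!$ terms.
Houston, Goucher and Johnston \cite{hgj} lowered this to the Bell number $B_n$,
and Ju, Choi and Kim \cite{jck} recently lowered it to $B_n - 2^{n-1} + n + 1$.
Each of these is $n^{(1-o(1))n}$, whereas the known lower bounds
\cite{nw, derksen, hjk} are single exponential.
The question is which of these two rates of growth is closer to the truth.

We will write $r(n)$ for the tensor rank of the $n \times n$ determinant over
$\QQ$.
This bounds the rank over every field of characteristic zero.
All logarithms are to base $2$.
Our main theorem shows that the rank is close to single exponential:

\begin{theorem}[Rank]\label{thm:rank}
There is an absolute constant $C$ such that, for all $n \geq 4$,
\[
r(n) \leq 2^{C n (\log\log n)^2}.
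\]
\end{theorem}

The proof is recursive.
If the rows of a matrix are cut into $k$ blocks of sizes $n_1, \dots, n_k$,
then the Laplace expansion gives $r(n) \leq k^n\, r(n_1) \cdots r(n_k)$.
The factor $k^n$ pays for recording which block uses which column.
Our second theorem says that one can pay much less, even when $k$ is a power
of $n$:

\begin{theorem}[Splitting]\label{thm:split}
There is an absolute constant $n_0$ with the following property.
Let
\begin{itemize}
\item $n \geq n_0$ and $1 \leq k \leq n^{1/3}$ be integers, and
\item $n = n_1 + \dots + n_k$, where each $n_g$ is $\lfloor n/k \rfloor$ or
$\lfloor n/k \rfloor + 1$.
\end{itemize}
Then
\[
r(n) \leq (\log n)^{34 n} \prod_{g=1}^k r(n_g).
\]
\end{theorem}

Here is the idea.
The determinant is the top coefficient of a product of $n$ linear forms in
anticommuting variables.
We change each of these forms by a coboundary.
This trades nearly all of the anticommuting variables for {\em commuting}
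variables, which all of the blocks share, together with new anticommuting
variables, each of which belongs to a single block.
The new anticommuting variables produce the small determinants.
The commuting variables are cheap, because there are few monomials in them.

Section~\ref{sec:tools} collects the standard facts that we need, and
Section~\ref{sec:comb} constructs two combinatorial objects.
In Section~\ref{sec:local}, we show that the determinant can be recovered from
the top degree part of a suitable differential form.
We build such a form in Section~\ref{sec:split}, where Theorem~\ref{thm:split}
is proved, and we deduce Theorem~\ref{thm:rank} in Section~\ref{sec:rank}.
Section~\ref{sec:apps} contains applications.
We do not obtain a bound of the form $2^{O(n)}$, and this and other remaining
questions are discussed in Section~\ref{sec:open}.

\section{The tools}\label{sec:tools}

\subsection{General}

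We write $[n] = \{1, \dots, n\}$, and $A + E = \{ a + e : a \in A,\ e \in E \}$
for subsets $A, E$ of $\Z^d$.
An $n$-linear form is {\em simple} if it is a product of linear forms, one in
each argument.
Three elementary facts will be used:
\begin{enumerate}
\item Applying a linear map to each argument of a multilinear form does not
increase its rank.
\item The rank of a product of multilinear forms in disjoint sets of arguments
is at most the product of their ranks.
\item If a rational multilinear form is a complex linear combination of some
rational simple forms, then it is a rational linear combination of the same
forms.
\end{enumerate}
The third holds because a rational linear system with a complex solution has
a rational solution.
We will also need interpolation, in the following form.

\begin{lemma}\label{lem:eval}
Let $\cP$ be a space of complex polynomials of finite dimension $H$.
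There are $H$ rational points such that every linear functional on $\cP$ is a
linear combination of the evaluations at these points.
\end{lemma}
\begin{proof}
No nonzero polynomial vanishes at all rational points, so the evaluations at
rational points span the dual of $\cP$.
Choose a basis from among them.
\end{proof}

\subsection{Differential forms}

A {\em $(0,i)$-form} on $\C^\nu$ is a linear combination, with smooth
coefficients, of products of $i$ of the differentials
$d\bar{z}_1, \dots, d\bar{z}_\nu$.
As usual, $\db = \sum_j d\bar{z}_j \, \partial / \partial \bar{z}_j$.
The only analytic result that we use is the vanishing of compactly supported
Dolbeault cohomology below the top degree.
It is the case $\C^\nu$ of a theorem of Serre on Stein manifolds \cite{serre}.

\begin{theorem}\label{thm:serre}
Let $1 \leq i \leq \nu - 1$, and let $\omega$ be a compactly supported
$(0,i)$-form on $\C^\nu$ with $\db \omega = 0$.
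Then $\omega = \db \gamma$ for some compactly supported $(0,i-1)$-form $\gamma$.
\end{theorem}

\section{Shifts and labels}\label{sec:comb}

From now on, $L = \lceil \log n \rceil$.
The columns of the determinant will be indexed by a set $A$ of lattice points,
and each block of rows will be assigned a {\em shift} from a second set $E$.
We want the translates $A + e$ to overlap heavily, while each shift is an
extreme point of $E$.
Taking lattice points on a sphere for such a purpose is Behrend's idea
\cite{behrend}, familiar also from the construction of Ruzsa and Szemer\'edi
\cite{rs}.

\begin{lemma}\label{lem:shifts}
For all sufficiently large $n$, there are $d \geq 1$ and finite sets
$A, E \subseteq \Z^d$ such that
\begin{enumerate}
\item $|A| = n$, $|E| \geq n^{1/3}$ and $|A + E| \leq 3 L^2 n$,
\item $0 \leq \ip{e}{a} < L^4$ for all $e \in E$ and $a \in A$, and
\item $\ip{e}{e - e'} \geq 1$ for all distinct $e, e' \in E$.
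\end{enumerate}
\end{lemma}
\begin{proof}
Let $d$ be the least integer with $L^{2d} \geq n$, so that $d \leq L$ and
$L^{2d} \leq L^2 n$.
Let $A$ be any set of $n$ points in $\{0, \dots, L^2 - 1\}^d$.
The cube $\{0, \dots, L-1\}^d$ has $L^d \geq \sqrt{n}$ points, and their
squared lengths take at most $d(L-1)^2 + 1 \leq L^3$ values.
Hence it contains a set $E$ of at least $\sqrt{n}/L^3 \geq n^{1/3}$ points of
equal length.
We have
\[
|A + E| \leq (L^2 + L)^d = L^{2d} (1 + 1/L)^d \leq 3 L^2 n
\AND
0 \leq \ip{e}{a} < d L^3 \leq L^4.
\]
Finally, since $e$ and $e'$ have the same length, the integer $\ip{e}{e - e'}$
equals $\|e - e'\|^2/2$, which is positive.
\end{proof}

Each column will also carry a short list of {\em labels}, chosen so that no set
containing half of the labels contains the lists of many columns.
This is the usual expansion property of a random bipartite graph.

\begin{lemma}\label{lem:labels}
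Let $|A| = n$, let $q = 3L$, and let $N, t$ be positive integers with $N < Lt$.
There are maps $h_1, \dots, h_q : A \to [2N]$ such that, for every
$J \subseteq [2N]$ with $|J| \leq N$,
\[
\big| \{ a \in A : h_1(a), \dots, h_q(a) \in J \} \big| < t.
\]
\end{lemma}
\begin{proof}
Choose all of the values $h_p(a)$ independently and uniformly.
For a fixed $J$, the probability that some $t$ elements of $A$ have all of their
labels in $J$ is at most $n^t 2^{-qt} \leq 4^{-Lt}$.
There are at most $4^N < 4^{Lt}$ sets $J$.
\end{proof}

\section{The localization theorem}\label{sec:local}

In this section, we fix an integer $\nu \geq 1$ and work in the algebra $\cA$
generated over the smooth functions on $\C^\nu$ by
\begin{itemize}
\item finitely many commuting variables $x_\rho$, and
\item the elements $\theta_1, \dots, \theta_n, d\bar{z}_1, \dots, d\bar{z}_\nu$,
which anticommute with one another and commute with the $x_\rho$.
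\end{itemize}
For $\omega \in \cA$, we write $\omega_i$ for the part of $\omega$ that has
degree $i$ in the $d\bar{z}_j$.
In particular, $\omega_0(0)$ is a polynomial in $x$ and $\theta$, obtained by
evaluating the coefficients of $\omega_0$ at $z = 0$.
We say that $\omega$ is compactly supported if its coefficients are.

Suppose that for each $\rho$ we are given an element
\[
\psi_\rho = \sum_{a=1}^n \psi_{\rho,a}(z)\, \theta_a,
\]
where the $\psi_{\rho,a}$ are complex linear forms on $\C^\nu$.
Define
\[
Q = \sum_\rho \psi_\rho \frac{\partial}{\partial x_\rho}
\AND
\delta = \db + Q.
\]
Both $\db$ and $Q$ are odd derivations of $\cA$.
We have $Q^2 = 0$ because the $\psi_\rho$ anticommute and do not involve $x$,
and $\db Q + Q \db = 0$ because the $\psi_{\rho,a}$ are holomorphic.
Hence $\delta$ is an odd derivation with $\delta^2 = 0$.
Combining a Koszul differential with $\db$ in this way is standard in the theory
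of multidimensional residues (see \cite[Chapter 5]{gh}).

\begin{lemma}\label{lem:stairs}
Let $\omega \in \cA$ be compactly supported, with $\delta \omega = 0$ and
$\omega_\nu = 0$.
Then $\omega_0(0) = 0$.
\end{lemma}
\begin{proof}
We prove by induction on $i \in \{0, \dots, \nu - 1\}$ that the conclusion holds
whenever $\omega_j = 0$ for all $j > i$.
Under this assumption, the part of $\delta \omega = 0$ of degree $i + 1$ reads
$\db \omega_i = 0$.

If $i = 0$, then the coefficients of $\omega_0$ are holomorphic and compactly
supported, so they vanish.
If $i \geq 1$, apply Theorem~\ref{thm:serre} to the coefficient of each
monomial in $x$ and $\theta$.
This gives a compactly supported $\gamma \in \cA$, of degree $i - 1$ in the
$d\bar{z}_j$, with $\db \gamma = \omega_i$.
The element $\omega' = \omega - \delta \gamma$ is compactly supported, satisfies
$\delta \omega' = 0$, and has no part of degree $i$ or more.
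By induction, $\omega'_0(0) = 0$.
But $\omega_0 - \omega'_0 = Q \gamma_0$, which vanishes at $z = 0$ because every
$\psi_\rho$ does.
\end{proof}

\begin{theorem}[Localization]\label{thm:local}
Let $\Omega : (\C^n)^n \to \cA$ be a multilinear map such that, for every
$v = (v_1, \dots, v_n)$,
\begin{itemize}
\item $\Omega(v)$ is compactly supported,
\item $\delta \Omega(v) = 0$, and
\item $\Omega(v)_0(0) = \det(v)\, \theta_1 \cdots \theta_n$.
\end{itemize}
Then there is a linear functional $\Phi$ on the span of the elements
$\Omega(v)_\nu$ such that
\[
\det(v) = \Phi\big( \Omega(v)_\nu \big) \quad \text{for all $v$}.
\]
\end{theorem}
\begin{proof}
We need only check that this formula respects linear relations.
If $\sum_s \kappa_s \Omega(v^s)_\nu = 0$, then Lemma~\ref{lem:stairs} applies
to $\omega = \sum_s \kappa_s \Omega(v^s)$ and gives
$\sum_s \kappa_s \det(v^s) = 0$.
\end{proof}

For the rest of the paper, fix a smooth function $\chi : \C \to [0,1]$ that
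vanishes near $0$ and satisfies $\chi(w) = 1$ for $|w| \geq 1$.

\begin{example}
Let $n = \nu = 1$ and $Qx = z\theta$.
Then
\[
\theta - \delta\left( \frac{\chi(z)}{z}\, x \right)
= (1 - \chi(z))\, \theta - \frac{x}{z}\, \db \chi
\]
is killed by $\delta$, is supported in the closed unit disc, and equals $\theta$
at the origin.
Its top degree part involves $x$ in place of $\theta$.
\end{example}

\section{The splitting theorem}\label{sec:split}

We now prove Theorem~\ref{thm:split}.
Throughout the section, $n$ is sufficiently large, the integers
$k, n_1, \dots, n_k$ are as in that theorem, and
\[
m = \lfloor n/k \rfloor, \qquad
t = \lceil m/L \rceil, \qquad
N = m - t, \qquad
q = 3L, \qquad
D = L^4, \qquad
\nu = kN.
\]
Note that $1 \leq N < Lt$.
We will use the following setup:
\begin{itemize}
\item $A$ and $E$ are given by Lemma~\ref{lem:shifts}, and $e_1, \dots, e_k$ are
distinct elements of $E$.
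We fix an ordering of $A$, and use $A$ to index both the coordinates of $\C^n$
and the variables $\theta$.
\item $h_1, \dots, h_q : A \to [2N]$ are given by Lemma~\ref{lem:labels}.
\item A point of $\C^\nu$ is written $z = (z^1, \dots, z^k)$ with $z^g \in \C^N$.
For $g \in [k]$ and $j \in [2N]$, we set
\[
\ell_{g,j}(z) = \sum_{i=1}^N j^{\,i-1} z^g_i
\AND
\tau_{g,j}(z) = \chi(\ell_{g,j}(z)).
\]
For fixed $g$, any $N$ of the forms $\ell_{g,j}$ are linearly independent, since
their coefficients form a Vandermonde matrix.
\item There is one variable $x_{b,p}$ for each $b \in A + E$ and $p \in [q]$, and
\begin{equation}\label{eq:Q}
Q x_{b,p} = \psi_{b,p}
= \sum_{\substack{g \in [k],\ a \in A \\ a + e_g = b}} \ell_{g, h_p(a)}\, \theta_a .
\end{equation}
\end{itemize}

\subsection{The forms attached to one block}

Fix $g \in [k]$.
We will try to solve the relations (\ref{eq:Q}) for the $\theta_a$ while
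dividing only by the forms $\ell_{g,j}$ that belong to block $g$.
The method is elimination of leading terms, as in the Dedekind--Mertens lemma
on the coefficients of a product of polynomials (see \cite{hh}).

For $a \in A$ and $p \in [q]$, define
\[
u_{a,p} = \frac{\tau_{g,h_p(a)}}{\ell_{g,h_p(a)}}
\prod_{p' < p} \big( 1 - \tau_{g,h_{p'}(a)} \big)
\AND
\pi_a = \prod_{p=1}^q \big( 1 - \tau_{g,h_p(a)} \big).
\]
The numerator of $u_{a,p}$ vanishes on a neighborhood of the zero set of its
denominator.
We extend $u_{a,p}$ by zero there, which makes it smooth on $\C^\nu$.
By telescoping,
\begin{equation}\label{eq:tele}
\sum_{p=1}^q u_{a,p}\, \ell_{g,h_p(a)} = 1 - \pi_a .
\end{equation}

Let $\Pi$ be the diagonal $A \times A$ matrix with entries $\pi_a$, and let $K$
be the $A \times A$ matrix with entries
\[
K_{a,a'} =
\begin{cases}
\sum_{p=1}^q u_{a,p}\, \ell_{g',h_p(a')}
& \text{if $a' = a + e_g - e_{g'}$ for some $g' \neq g$} \\
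0 & \text{otherwise.}
\end{cases}
\]
Let $\theta$ and $y$ be the column vectors with entries $\theta_a$ and
\[
y_a = \sum_{p=1}^q u_{a,p}\, x_{a + e_g, p}.
\]

\begin{lemma}\label{lem:tri}
We have $Qy = (I + K - \Pi)\, \theta$ and $K^D = 0$.
\end{lemma}
\begin{proof}
Substitute (\ref{eq:Q}) into $Q y_a$.
The terms that come from the shift $e_g$ add up to $(1 - \pi_a) \theta_a$ by
(\ref{eq:tele}), and the others add up to $\sum_{a'} K_{a,a'} \theta_{a'}$.
This proves the first claim.

If $K_{a,a'} \neq 0$, then
$\ip{e_g}{a'} - \ip{e_g}{a} = \ip{e_g}{e_g - e_{g'}} \geq 1$ by
Lemma~\ref{lem:shifts}.
Since $\ip{e_g}{a}$ lies in $[0, D)$ for all $a \in A$, there is no chain of $D$
such steps, and so $K^D = 0$.
\end{proof}

It follows that $(I + K)^{-1} = \sum_{i < D} (-K)^i$.
We define
\[
s = (I + K)^{-1} y
\AND
c_g = \theta - \delta s,
\]
and write $c_{g,a}$ for the entries of the vector $c_g$.
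Since $Q$ is linear over the smooth functions, Lemma~\ref{lem:tri} gives
$Qs = \theta - (I + K)^{-1} \Pi\, \theta$, and therefore
\begin{equation}\label{eq:c}
c_g = (I + K)^{-1} \Pi\, \theta - \db s .
\end{equation}

\begin{lemma}\label{lem:block}
The elements $c_{g,a}$ have the following properties:
\begin{enumerate}
\item $\delta c_{g,a} = 0$.
\item $c_{g,a} = \theta_a$ in a neighborhood of $z = 0$.
\item There is a constant $R$ such that every product
$c_{g,a_1} \cdots c_{g,a_{n_g}}$ vanishes wherever $\| z^g \| > R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first property follows from $\delta \theta_a = 0$ and $\delta^2 = 0$.
Near the origin, all of the $u_{a,p}$ vanish, so $s = 0$ there.
This gives the second.

For the third, note that any $N$ of the inequalities $|\ell_{g,j}(z)| \leq 1$
confine $z^g$ to a bounded set.
Hence there is an $R$ such that, at any point $z$ with $\| z^g \| > R$, the set
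\[
J = \{ j \in [2N] : |\ell_{g,j}(z)| \leq 1 \}
\]
has fewer than $N$ elements.
Fix such a point, and let $S$ be the set of $a \in A$ whose labels all lie in
$J$.
Then $|S| < t$ by Lemma~\ref{lem:labels}.

If $j \notin J$, then $\tau_{g,j}$ is identically $1$ near $z$.
So $\pi_a(z) = 0$ for $a \notin S$, and the first term of (\ref{eq:c}) involves,
at $z$, only the $\theta_a$ with $a \in S$.
The entries of $s$ are polynomials in the $u_{a,p}$, in holomorphic functions and
in $x$.
Near $z$, each $u_{a,p}$ is either zero or a polynomial in the $\tau_{g,j}$ with
holomorphic coefficients.
So the second term of (\ref{eq:c}) involves, at $z$, only the $\db \tau_{g,j}$
with $j \in J$.

Thus, at $z$, every $c_{g,a}$ is a linear combination over $\C[x]$ of the same
$|S| + |J|$ anticommuting elements.
Since $|S| + |J| < t + N = m \leq n_g$, a product of $n_g$ of them is zero.
\end{proof}

Next, we record how complicated the coefficients of $c_{g,a}$ are.
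Let $U \subseteq \C^\nu$ be the dense open set on which none of the $2kN$ forms
$\ell_{g',j}$ vanishes.
Let $w$ be a list of $6kN$ independent indeterminates, one for each of the
functions
\[
\tau_{g',j}, \qquad \ell_{g',j}, \qquad 1/\ell_{g',j}
\qquad (g' \in [k],\ j \in [2N]).
\]
For $f \in \C[w,x]$, we write $\widetilde{f}$ for the result of substituting
these functions on $U$ for the indeterminates $w$.

\begin{lemma}\label{lem:degree}
There are polynomials $\alpha_{g,a,a'}, \beta_{g,a,j} \in \Z[w,x]$, each of
degree at most $5L^5$ in $w$ and at most $1$ in $x$, such that on $U$
\[
c_{g,a} = \sum_{j \in [2N]} \widetilde{\beta}_{g,a,j}\, \db \tau_{g,j}
+ \sum_{a' \in A} \widetilde{\alpha}_{g,a,a'}\, \theta_{a'} .
\]
\end{lemma}
\begin{proof}
Read the formulas for $u_{a,p}$, $\pi_a$ and $K_{a,a'}$ as polynomials in $w$.
Their degrees are at most $q + 1$, $q$ and $q + 2$, respectively.
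Hence the entries of
\[
\sum_{i < D} (-K)^i\, \Pi
\AND
s = \sum_{i < D} (-K)^i y
\]
are given by integer polynomials of degree at most $(q+2) D \leq 5 L^5$ in $w$
and at most $1$ in $x$.
Let the $\alpha_{g,a,a'}$ be the entries of the first matrix.
Let $\beta_{g,a,j}$ be minus the partial derivative of $s_a$ with respect to the
indeterminate that stands for $\tau_{g,j}$.
No $\tau_{g',j}$ with $g' \neq g$ occurs in $s_a$, and the functions
$\ell_{g',j}^{\pm 1}$ are holomorphic on $U$.
The formula now follows from (\ref{eq:c}) and the chain rule.
\end{proof}

\subsection{Multiplying the blocks together}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Cut $[n]$ into consecutive intervals $I_1, \dots, I_k$ with $|I_g| = n_g$.
For vectors $v_i = (v_{i,a})_{a \in A}$, define
\[
\Omega(v_1, \dots, v_n)
= \prod_{g=1}^k \ \prod_{i \in I_g} \Big( \sum_{a \in A} v_{i,a}\, c_{g,a} \Big),
\]
where the factors are taken in increasing order of $i$.
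By Lemma~\ref{lem:block}, we have $\delta \Omega(v) = 0$ and
$\Omega(v)_0(0) = \det(v)\, \theta_1 \cdots \theta_n$.
The same lemma shows that $\Omega(v)$ vanishes as soon as any one of the
$\| z^g \|$ is large, so it is compactly supported.
Theorem~\ref{thm:local} therefore provides a linear functional $\Phi$ with
\begin{equation}\label{eq:phi}
\det(v) = \Phi\big( \Omega(v)_\nu \big).
\end{equation}
A smooth form is determined by its restriction to $U$.
We may therefore regard $\Phi$ as a functional on these restrictions, and extend
it linearly (in any way) to the algebra defined like $\cA$ over $U$.

We now expand $\Omega(v)_\nu$ on $U$.
For $g \in [k]$, form the matrix whose rows are indexed by $i \in I_g$, whose
columns are indexed by $j \in [2N]$ followed by $a' \in A$, and whose entries
are
\[
\sum_a v_{i,a}\, \beta_{g,a,j}
\AND
\sum_a v_{i,a}\, \alpha_{g,a,a'} .
\]
For $J \subseteq [2N]$ and $S \subseteq A$ with $|J| + |S| = n_g$, let
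$M_{g,J,S}(v) \in \C[w,x]$ be its maximal minor on the columns $J$ and $S$.
Let $\eta_{g,J,S}$ be the product, in the same order, of the $\db \tau_{g,j}$
with $j \in J$ and the $\theta_{a'}$ with $a' \in S$.
By Lemma~\ref{lem:degree} and anticommutativity,
\[
\prod_{i \in I_g} \Big( \sum_{a} v_{i,a}\, c_{g,a} \Big)
= \sum_{|J| + |S| = n_g} \widetilde{M}_{g,J,S}(v)\, \eta_{g,J,S} .
\]
The functions $\tau_{g,j}$ depend only on $z^g \in \C^N$, so $\eta_{g,J,S} = 0$
when $|J| > N$.
To reach total degree $\nu = kN$, every block must therefore have $|J| = N$.
Call a list $P = (J_g, S_g)_{g \in [k]}$ with $|J_g| = N$ and
$|S_g| = n_g - N$ a {\em pattern}, and set
\[
M_P(v) = \prod_{g=1}^k M_{g,J_g,S_g}(v)
\AND
\eta_P = \prod_{g=1}^k \eta_{g,J_g,S_g} .
\]
Then (\ref{eq:phi}) becomes
\begin{equation}\label{eq:patterns}
\det(v) = \sum_P \Phi\big( \widetilde{M}_P(v)\, \eta_P \big).
\end{equation}
Since $n - kN \leq k(t+1) \leq n/L + 2k$, the number of patterns is at most
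\begin{equation}\label{eq:count}
4^{kN} n^{\,n - kN} \leq 4^n\, 2^{\,n + 2kL} \leq 16^n .
\end{equation}

Let $\cP$ be the space of polynomials in $\C[w,x]$ of degree at most $5L^5 n$ in
$w$ and at most $n$ in $x$.
By Lemma~\ref{lem:degree}, it contains every $M_P(v)$.
There are at most $6n$ indeterminates $w$, and there are
$q\, |A + E| \leq 9 L^3 n$ variables $x$.
The standard bound $\binom{a}{b} \leq (\mathrm{e}\, a/b)^b$ gives
\begin{equation}\label{eq:dim}
H := \dim \cP
\leq \binom{5L^5 n + 6n}{6n} \binom{9L^3 n + n}{n}
\leq (3L^5)^{6n} (30 L^3)^n .
\end{equation}

Let $\xi_1, \dots, \xi_H$ be the rational points given by Lemma~\ref{lem:eval}.
For each pattern $P$, the map $f \mapsto \Phi(\widetilde{f}\, \eta_P)$ is a linear
functional on $\cP$ that does not depend on $v$.
Hence (\ref{eq:patterns}) implies that there are complex numbers $\kappa_{P,l}$
such that, for all $v$,
\begin{equation}\label{eq:final}
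\det(v) = \sum_P \sum_{l=1}^H \kappa_{P,l} \prod_{g=1}^k M_{g,J_g,S_g}(v)(\xi_l).
\end{equation}
Each factor $M_{g,J_g,S_g}(v)(\xi_l)$ is an $n_g \times n_g$ determinant in which
row $i \in I_g$ is the image of $v_i$ under a rational linear map.
It is therefore a sum of at most $r(n_g)$ rational simple forms in the arguments
$(v_i)_{i \in I_g}$.
Multiplying out (\ref{eq:final}), and using the three facts from
Section~\ref{sec:tools} together with (\ref{eq:count}) and (\ref{eq:dim}), we get
\[
r(n) \leq \big( 16 \cdot 3^6 \cdot 30 \cdot L^{33} \big)^n \prod_{g=1}^k r(n_g)
\leq (\log n)^{34 n} \prod_{g=1}^k r(n_g)
\]
for all sufficiently large $n$.
\end{proof}

\section{The rank theorem}\label{sec:rank}

It remains to iterate Theorem~\ref{thm:split}.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For real $X \geq 1$, set
\[
F(X) = \max_{1 \leq n \leq X} \frac{\log r(n)}{n}.
\]
After increasing $n_0$, we may assume that $n_0 \geq 4$ and that, for
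$n \geq n_0$, the choice $k = \lfloor n^{1/3} \rfloor$ makes every $n_g$ at most
$n^{3/4}$.
Theorem~\ref{thm:split} then gives
\[
\frac{\log r(n)}{n}
\leq 34 \log\log n + \sum_{g=1}^k \frac{n_g}{n} \cdot \frac{\log r(n_g)}{n_g}
\leq 34 \log\log n + F(n^{3/4}).
\]
Hence, for $X \geq n_0$,
\[
F(X) \leq \max\big\{ F(n_0),\ 34 \log\log X + F(X^{3/4}) \big\}.
\]
Since $(3/4)^3 < 1/2$, at most $3 \log\log n$ applications of the map
$X \mapsto X^{3/4}$ take $n$ below $n_0$.
So for all $n \geq 4$,
\[
F(n) \leq F(n_0) + 102 (\log\log n)^2,
\]
and the theorem holds with $C = F(n_0) + 102$.
\end{proof}

\section{Applications}\label{sec:apps}

We give some consequences of Theorem~\ref{thm:rank}.
They hold over every field of characteristic zero.

\subsection{Waring rank and mixed discriminants}

The {\em Waring rank} of a homogeneous polynomial of degree $n$ is the least
number of $n$th powers of linear forms needed to obtain it as a linear
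combination.
For the determinant, Johns and Teitler \cite{jt} proved the upper bound
$n \cdot n!$ over $\C$, and the best published bound for large $n$ is
$2^{n-1}(B_n - 2^{n-1} + n + 1)$ \cite{jck}.
The {\em mixed discriminant} is the symmetric $n$-linear form on $n \times n$
matrices whose value at $(X, \dots, X)$ is $\det X$.

\begin{corollary}\label{cor:waring}
The Waring rank of the $n \times n$ determinant and the tensor rank of the
$n \times n$ mixed discriminant are both at most $2^{O(n (\log\log n)^2)}$.
\end{corollary}
\begin{proof}
Apply the polarization identity
\[
f_1 \cdots f_n = \frac{1}{2^{n-1} n!}
\sum_{\epsilon_2, \dots, \epsilon_n \in \{\pm 1\}}
\epsilon_2 \cdots \epsilon_n\, (f_1 + \epsilon_2 f_2 + \dots + \epsilon_n f_n)^n
\]
to each term of (\ref{eq:rank}).
This gives $\det X = \sum_s \kappa_s \lambda_s(X)^n$ with at most $2^{n-1} r(n)$
linear forms $\lambda_s$.
The mixed discriminant is then
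$\sum_s \kappa_s \lambda_s(X_1) \cdots \lambda_s(X_n)$.
\end{proof}

\subsection{Pfaffians and Hamiltonian cycles}

For a matrix $X$, we write $X_{S,T}$ for the submatrix with rows $S$ and columns
$T$, and $\overline{S}$ for the complement of $S$.
The {\em Hamiltonian cycle polynomial} of an $n \times n$ matrix is
$\ham X = \sum_\sigma \prod_i X_{i,\sigma(i)}$, where $\sigma$ runs over the
permutations of $[n]$ that have a single cycle.
It is multilinear in the rows of $X$.

\begin{corollary}
The Waring rank of the $2n \times 2n$ Pfaffian and the tensor rank of the
$n \times n$ Hamiltonian cycle polynomial are both at most
$2^{O(n (\log\log n)^2)}$.
\end{corollary}
\begin{proof}
Let $X$ be skew-symmetric of order $2n$, and let $|S| = n$.
The terms of $\Pf X$ whose matchings join $S$ to $\overline{S}$ add up to
$\pm \det X_{S,\overline{S}}$, with a sign that depends only on $S$.
Each matching arises from exactly $2^n$ sets $S$, so
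\[
\Pf X = 2^{-n} \sum_{|S| = n} \pm \det X_{S,\overline{S}} .
\]
This sum has at most $4^n$ terms, and Corollary~\ref{cor:waring} applies to each.

For the second claim, we use an identity of Goulden and Jackson \cite{gj}:
\[
\ham X = \sum_{S \subseteq [n] \setminus \{1\}}
\det(-X_{S,S})\, \perm(X_{\overline{S},\overline{S}}).
\]
(A permutation with $c$ cycles appears on the right with coefficient
$\sum_j (-1)^j \binom{c-1}{j}$, which is $1$ if $c = 1$ and $0$ otherwise.)
There are $2^{n-1}$ terms.
Each permanent has rank at most $2^n$ by Ryser's formula \cite{ryser}, and
Theorem~\ref{thm:rank} bounds the rank of each determinant.
\end{proof}

\section{Open Problems}\label{sec:open}

The main question left open is whether $r(n) = 2^{O(n)}$.
The two factors of $\log\log n$ in Theorem~\ref{thm:rank} have different sources.
One is the cost $(\log n)^{O(n)}$ of a single splitting, which comes from the
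count of monomials in (\ref{eq:dim}).
The other is the number of splittings, which is large because
Lemma~\ref{lem:shifts} only supplies enough shifts to reduce $n$ to a fixed power
of $n$.
A splitting of the same cost into blocks of size $(\log n)^{O(1)}$ would give
$r(n) \leq (\log n)^{O(n)}$.

Our proof uses smooth functions, and it gives no control over the denominators of
the resulting decomposition.
In characteristic $p$, the formula of \cite{hgj} has at most $p^n$ nonzero
terms, so the bound of Theorem~\ref{thm:rank} also holds when
$\log p = O((\log\log n)^2)$.
We have not proved it uniformly over all fields.

Finally, the constant $n_0$ is very large, and nothing here improves the bounds
for small matrices.
For example, the rank of the $5 \times 5$ determinant is only known to lie between
$27$ and $42$ \cite{hjk, jck}.

\begin{thebibliography}{99}

\bibitem{behrend}
F.~A. Behrend.
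On sets of integers which contain no three terms in arithmetical progression.
{\em Proc. Natl. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{derksen}
H.~Derksen.
On the nuclear norm and the singular value decomposition of tensors.
{\em Found. Comput. Math.} 16 (2016), 779--811.

\bibitem{glynn}
D.~G. Glynn.
The permanent of a square matrix.
{\em European J. Combin.} 31 (2010), 1887--1891.

\bibitem{gj}
I.~P. Goulden and D.~M. Jackson.
The enumeration of directed closed Euler trails and directed Hamiltonian circuits
by Lagrangian methods.
{\em European J. Combin.} 2 (1981), 131--135.

\bibitem{gh}
P.~Griffiths and J.~Harris.
{\em Principles of Algebraic Geometry}.
Wiley, 1978.

\bibitem{hjk}
J.~I. Han, J.-H. Ju and Y.~Kim.
Recursive Koszul flattenings of determinant and permanent tensors.
Preprint, 2025.

\bibitem{hh}
W.~Heinzer and C.~Huneke.
The Dedekind--Mertens lemma and the contents of polynomials.
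{\em Proc. Amer. Math. Soc.} 126 (1998), 1305--1309.

\bibitem{hgj}
R.~Houston, A.~P. Goucher and N.~Johnston.
A new formula for the determinant and bounds on its tensor and Waring ranks.
{\em Combin. Probab. Comput.} 33 (2024), 769--794.

\bibitem{jt}
G.~Johns and Z.~Teitler.
An improved upper bound for the Waring rank of the determinant.
{\em J. Commut. Algebra} 14 (2022).

\bibitem{jck}
J.-H. Ju, H.~Choi and T.~Kim.
Improved upper bounds for the rank of the determinant tensor via Glynn's formula.
arXiv:2610.18394, 2026.

\bibitem{nw}
N.~Nisan and A.~Wigderson.
Lower bounds on arithmetic circuits via partial derivatives.
{\em Comput. Complexity} 6 (1996/97), 217--234.

\bibitem{rs}
I.~Z. Ruzsa and E.~Szemer\'edi.
Triple systems with no six points carrying three triangles.
In {\em Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18,
North-Holland, 1978, 939--945.

\bibitem{ryser}
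H.~J. Ryser.
{\em Combinatorial Mathematics}.
Carus Mathematical Monographs 14, Mathematical Association of America, 1963.

\bibitem{serre}
J.-P. Serre.
Un th\'eor\`eme de dualit\'e.
{\em Comment. Math. Helv.} 29 (1955), 9--26.

\end{thebibliography}

\end{document}
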